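# Lê's conjecture in all dimensions, and Bobadilla's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an injective holomorphic germ $(\mathbb C^d,0)\to(\mathbb C^{d+1},0)$ has corank at most one, and that its image is an equisingular family of plane branches. We also prove Fernández de Bobadilla's conjecture that a one-dimensional critical locus with constant vanishing cohomology is smooth, in any number of variables.

## 1. Introduction

Relative morsification [FB1] studies a non-isolated singularity by separating its generic behaviour along the critical locus from its special points. A basic question in this subject is whether a special point can be invisible to topology. Two conjectures, due to Lê and to Fernández de Bobadilla, say that in two natural situations it cannot. We prove both.

**Theorem A.** *Let $\psi:(\mathbb C^d,0)\to(\mathbb C^{d+1},0)$ be a holomorphic germ with an injective representative. Then $\operatorname{rank}d\psi_0\ge d-1$. If $\psi$ is not an embedding, then in suitable coordinates*
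$$\psi(t,s)=(t,\ s^p,\ z(t,s)),\qquad t\in\mathbb C^{d-1},$$
*where the plane branches $s\mapsto(s^p,z(t,s))$ all have multiplicity $p$ and the same Puiseux characteristic.*

By Mumford's theorem, a surface germ in $\mathbb C^3$ whose link is homeomorphic to $S^3$ is the image of such a germ with $d=2$ [FB2, Fact 1]. This gives Lê's conjecture in its original form.

**Corollary.** *A reduced surface germ in $\mathbb C^3$ whose link is homeomorphic to $S^3$ is the total space of an equisingular family of irreducible plane curves.*

Now let $f:(\mathbb C^{n+1},0)\to(\mathbb C,0)$, $n\geq 1$, have a one-dimensional critical locus $\Sigma$ and Milnor fibre $F_f$. Let $\mu_C$ be the transversal Milnor number along a branch $C$ of $\Sigma$. Massey's invariant [Ma] is
$$\beta_f=\tilde b_n(F_f)-\tilde b_{n-1}(F_f)+\sum_C\mu_C\ \ge 0 .$$
It vanishes exactly when the reduced rational cohomology of $F_f$ is the sum of those of the transversal Milnor fibres.

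**Theorem B.** *If $\beta_f=0$, then $\Sigma$ is smooth, and $f$ is a $\mu$-constant family of isolated singularities along $\Sigma$.*

### Previous results, and what is new

Némethi [Ne] studied the rank problem in Theorem A. Keilen and Mond [KM] found a gap in his argument for a class of surfaces. For $d=2$ the conjecture was proved for cyclic covers by Luengo and Pichon [LP], and for surfaces containing a smooth curve by Fernández de Bobadilla [FB2]. Peñafort Sanchis [Pe] proved the rank bound for reflection maps in every dimension and asked whether it holds in general.

The strongest general result is due to Portilla Cuadrado [Po]. Using knot Floer homology, he shows that a counterexample with $d=2$ has order 2, 3 or 4. He also announces that these remaining orders have been excluded with the help of ChatGPT, in a paper to appear. I have not seen that argument and claim no priority for the statement when $d=2$. The proof below is independent of [Po] and treats all orders at once.

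Theorem B is Bobadilla's conjecture in the general form stated in [Ma, HM], also called the beta conjecture. Massey proved that $\beta_f=0$ forces $\Sigma$ to be irreducible. Smoothness was known only in special cases, including non-reduced plane curves and their generalized suspensions [HM, Si].

To my knowledge, Theorem A for $d\ge3$ and Theorem B are new.

### Method

For $d=2$ we project the image onto a plane, with degree $m$. By injectivity, a general fibre is a configuration of $m$ distinct points of $\mathbb C$. For $0<\kappa<1/m$, functions on such configurations carry a flat hypergeometric metric, which comes from Deligne–Mostow [DM] and Thurston [Th]. The maximum principle turns bounds at general points of the branch curve into bounds at the origin (§§2–3).

A residue duality then shows that, as $\kappa$ increases, some coordinate function on the source keeps bounded norm (§4). For $\kappa$ near $1/m$ this is incompatible with $d\psi_0=0$. Higher dimensions follow by extension across the origin (§5).

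Theorem B is proved separately in §6. It uses the idea behind Schnell and Yang's centre of minimal exponent [SY], which generalizes Kawamata's theorem that minimal log canonical centres are normal.

## 2. A flat metric on configurations

Fix $m\ge2$ and $0<\kappa<1/m$. Let $Z=\{z_1,\dots,z_m\}$ be distinct points of $\mathbb C$, and put $\Pi(\tau)=\prod_i(\tau-z_i)$. For $\rho\in\mathbb C^m$ with $\sum\rho_i=0$, define
$$r(\tau)=\sum_i\frac{\rho_i}{\tau-z_i},\qquad \|\rho\|^2=\int_{\mathbb C}|r|^2\,|\Pi|^{2\kappa}\,dA .$$
The integral converges because $\kappa>0$, $r=O(|\tau|^{-2})$ at infinity, and $m\kappa<1$. For $v\in\mathbb C^m$, taken modulo constants, let $\|v\|$ be the dual norm under $\langle v,\rho\rangle=\sum v_i\rho_i$.

**Lemma 1.** *If $Z$, $\rho$ and $v$ depend holomorphically on parameters, then $\|\rho\|^2$ and $\|v\|^2$ are continuous and plurisubharmonic.*

*Proof.* We work locally in $Z$. Cut $\mathbb C$ along disjoint parallel rays $L_i$ starting at the $z_i$, numbered counterclockwise at infinity. The complement is simply connected. On it, choose a branch of $\Pi^\kappa$ depending holomorphically on $Z$. Let $F$ be the primitive of $\Pi^\kappa r\,d\tau$ with $F(z_1)=0$. The numbers $a_i=F(z_i)$ are linear in $\rho$ and holomorphic in $Z$.

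Since $F'=O(|\tau|^{m\kappa-2})$, the function $F$ has a limit $c_i$ at infinity between $L_i$ and $L_{i+1}$, with indices taken mod $m$. Let $F_+$ and $F_-$ be its boundary values on the left and right of $L_i$. Put $q=e^{2\pi\sqrt{-1}\kappa}$. Then
$$F_--a_i=q(F_+-a_i),\qquad\text{so}\qquad c_{i-1}-a_i=q(c_i-a_i).$$
As $q^m\ne1$, these equations express the $c_i$ linearly in the $a_i$, with coefficients independent of $Z$.

Apply Stokes' theorem. Circles around the $z_i$ and around infinity contribute nothing in the limit, so
$$\|\rho\|^2=\frac{\sqrt{-1}}2\sum_i\int_{L_i}\bigl(F_+\,d\bar F_+-F_-\,d\bar F_-\bigr)=\frac{\sqrt{-1}}2(1-\bar q)\sum_i a_i\,\overline{(c_i-a_i)} .$$
This is a form in $(a_2,\dots,a_m)$ with constant coefficients. It follows that $\Phi_Z:\rho\mapsto(a_2,\dots,a_m)$ is injective, hence an isomorphism, and that the form is positive definite.

Thus $\|\rho\|$ and $\|v\|$ are fixed Hermitian norms of the holomorphic vectors $\Phi_Z\rho$ and ${}^t\Phi_Z^{-1}v$. ∎

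We next compare $\|v\|$ with an explicit quantity. Put
$$\omega(z_i,z_j)=\prod_{l=1}^m\bigl(|z_i-z_j|+|z_i-z_l|\bigr)^\kappa,\qquad [v]=\max_{i\ne j}\frac{|v_i-v_j|}{\omega(z_i,z_j)} .$$

**Lemma 2.** *We have $C^{-1}[v]\le\|v\|\le C[v]$, where $C$ depends only on $m$ and $\kappa$.*

*Proof.* Take $\rho$ with $\rho_i=1$, $\rho_j=-1$ and all other entries zero. The substitution $\tau=z_i+(z_j-z_i)\xi$ gives
$$\|\rho\|^2\le\omega(z_i,z_j)^2\int|\xi|^{2\kappa-2}|\xi-1|^{2\kappa-2}(1+|\xi|)^{2\kappa(m-2)}\,dA .$$
The integral is finite, which proves the first inequality.

For the second, call a nonempty subset $T\subset Z$ a *cluster* if $T=Z$ or
$$g_T:=\operatorname{dist}(T,Z\setminus T)>4\operatorname{diam}T .$$
Singletons are clusters. Any two clusters are nested or disjoint, since otherwise $g_T\le\operatorname{diam}T'$ and $g_{T'}\le\operatorname{diam}T$. Choose a point $a_T$ in each cluster. For $T\ne Z$, let $T^+$ be the smallest strictly larger cluster, and put $\rho(T)=\sum_{z_i\in T}\rho_i$. Telescoping gives
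$$\langle v,\rho\rangle=\sum_{T\ne Z}\bigl(v(a_T)-v(a_{T^+})\bigr)\rho(T).\tag{1}$$

Put $R_k=2\cdot10^kg_T$. One of the annuli $R_k<|\tau-a_T|\le R_{k+1}$, $0\le k<m$, misses $Z$. The points of $Z$ in its inner disc form a cluster strictly containing $T$. Hence $|a_T-a_{T^+}|\le Cg_T$.

On the annulus $U=\{g_T/2<|\tau-a_T|<3g_T/4\}$ we have $|\tau-z_l|\ge(g_T+|a_T-z_l|)/8$ for every $l$. Therefore $\omega(a_T,a_{T^+})\le C|\Pi|^\kappa$ on $U$. The residue theorem and Cauchy–Schwarz give $|\rho(T)|^2\le C\int_U|r|^2\,dA$. Thus
$$\omega(a_T,a_{T^+})\,|\rho(T)|\le C\|\rho\|,$$
and (1) gives $|\langle v,\rho\rangle|\le C[v]\,\|\rho\|$. ∎

## 3. The main estimate for surfaces

In §§3–4, let $\psi=(x,y,z):(\mathbb C^2,0)\to(\mathbb C^3,0)$ be injective, and suppose for contradiction that $d\psi_0=0$. Write $(\mathcal O,\mathfrak m)$ for the local ring of the source.

The map $\psi$ is finite. After a general linear change of target coordinates, $\pi=(x,y)$ is finite of some degree $m\ge2$, and $|z|\le C|\pi|$. Let $D=\bigcup D_j$ be the critical curve of $\pi$, with reduced equation $h=\prod h_j$, and let $\Delta=\pi(D)$. We may assume that $x$ is nonconstant on every $D_j$.

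We work over arbitrarily small bidiscs $B=\{|x|<\varepsilon',\,|y|<\varepsilon\}$. We choose them so that $\Delta\subset\{|y|<\varepsilon/2\}$ and $\Delta\setminus0$ is an unramified cover of the punctured $x$-disc. Let $K_j$ be the field of meromorphic germs on $D_j$, and let $\mathcal O_j\subset K_j$ be the discrete valuation ring of bounded germs.

### Expansions along the critical curve

Near a point of $D_j\setminus0$, the map $\pi$ has the form $(x,\sigma)\mapsto(x,y_0(x)+\sigma^p)$, where $p=p_j\ge2$. Multiply $\sigma$ by a function of $x$ to obtain a coordinate $s$ with $s/h=1$ on $D_j$. This determines $s$ uniquely near $D_j\setminus0$. Locally, the fibres of $\pi$ are the orbits of $s\mapsto\zeta s$, where $\zeta^p=1$.

Each $v\in\mathcal O[1/h]$ has an expansion
$$v=\sum_kv_ks^k,$$
whose coefficients are locally functions of $x$. We regard them as functions on $D_j\setminus0$.

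These coefficients belong to $K_j$. Indeed, the vector field $\theta$ with $\theta x=0$ and $\theta h=1$ is meromorphic, so the Taylor coefficients of a holomorphic germ in the coordinates $(x,h)$ belong to $K_j$. Applying this to $y$ and taking a $p$-th root gives $s\in h+h^2K_j[[h]]$.

For $\zeta\ne1$, injectivity shows that $z(x,\zeta s)-z(x,s)$ vanishes only on $s=0$. It is therefore a unit times $s^{\gamma(\zeta)}$, where $\gamma(\zeta)$ is constant along $D_j\setminus0$. Put $\gamma(1)=\infty$ and define
$$M(\zeta)=\sum_{\eta^p=1}\min\bigl(\gamma(\zeta),\gamma(\eta)\bigr),\qquad M_k=\max\{M(\zeta):\zeta^p=1,\ \zeta^k\ne1\},$$
with $M_k=0$ if $p\mid k$. The number $M_k$ depends only on $j$ and on $k$ mod $p$. It satisfies
$$M_k\le M_1,\qquad M_{k+l}\le\max(M_k,M_l).\tag{2}$$

Fix $0<\kappa<1/m$. Call an integer $k\ge1$ **low**, **critical** or **high** on $D_j$ according as $k<\kappa M_k$, $k=\kappa M_k$ or $k>\kappa M_k$. All but finitely many $k$ are high. Imposing the conditions on every branch, define
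$$\begin{aligned}
R_\kappa&=\{v\in\mathcal O:\ v_k=0\text{ for all low }k\},\\
R_\kappa^+&=\{v\in R_\kappa:\ v_k=0\text{ for all critical }k\},\\
L_\kappa&=\{\rho\in\mathcal O[1/h]:\ \rho_{-k}=0\text{ for all high }k\}.
\end{aligned}$$

**Proposition 3.** *Let $v\in R_\kappa$ and $\rho\in L_\kappa$.*

*(a) Near $0$, we have $|v(P)-v(P')|\le C|\pi(P)|^{m\kappa}$ whenever $\pi(P)=\pi(P')\notin\Delta$.*

*(b) If $k$ is critical on $D_j$, then $v_k\rho_{-k}\in\mathcal O_j$.*

*Proof.* For $b\in B\setminus\Delta$, the function $z$ identifies $\pi^{-1}(b)$ with $m$ distinct points of $\mathbb C$. Let $\rho^\circ$ be $\rho$ minus its mean on the fibre. By Lemma 1, $\|v\|^2$ and $\|\rho^\circ\|^2$ are plurisubharmonic on $B\setminus\Delta$. We first show that they are bounded near $0$.

Fix $x_0\ne0$, and let $b$ tend to a point $b_0\in\Delta$ within the line $x=x_0$. The fibre splits into groups, one for each point of $\pi^{-1}(b_0)$. By injectivity, $z$ takes distinct values at these limit points. So $\omega$ stays bounded away from zero on pairs from different groups. Within a group $\{\eta s:\eta^p=1\}$, the definition of $\omega$ gives
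$$\omega(\eta s,\eta\zeta s)=(c_\zeta+o(1))\,|s|^{\kappa M(\zeta)},\tag{3}$$
where $c_\zeta>0$ depends on $x_0$ but not on $\eta$.

Fix a group. For a function $g$ on the fibre, define its Fourier component by
$$g^{(k)}(s)=\frac1p\sum_\eta\eta^{-k}g(\eta s)$$
on that group, and by zero on the other groups. If $p\nmid k$ and $b$ is close enough to $b_0$, then
$$[g^{(k)}]\le2[g].\tag{4}$$
For pairs inside the group, this follows by averaging and (3). For the other pairs, note that $|g^{(k)}|$ is at most the oscillation of $g$ on the group, which is $o(1)[g]$.

Since $g^{(k)}(\zeta s)=\zeta^kg^{(k)}(s)$, estimates (3) and (4) give
$$|g^{(k)}(s)|\le C(x_0)\,[g]\,|s|^{\kappa M_k}\qquad(p\nmid k).\tag{5}$$

Every exponent $k$ occurring in $v(\zeta s)-v(s)$ satisfies $k\ge\kappa M_k\ge\kappa M(\zeta)$. Hence $[v]$, and so $\|v\|$, stays bounded as $b\to b_0$.

The definition of $L_\kappa$ gives $\rho^{(-k)}=O(|s|^{-\kappa M_k})$ for every $k\ge1$. If $g$ has mean zero and $[g]\le1$, then $g$ is bounded, and
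$$\langle g,\rho^\circ\rangle=\sum_{\text{groups}}\ \sum_{k=1}^{p}p\,g^{(k)}(s)\,\rho^{(-k)}(s)$$
is bounded by (5). Unramified points count here as groups with $p=1$, and $\rho$ is holomorphic at them. By Lemma 2, $\|\rho^\circ\|$ also stays bounded as $b\to b_0$.

On each disc $x=x_0\neq 0$, the two squared norms are thus subharmonic off a finite set and bounded near that set. By the maximum principle, for $|x_0|\le\varepsilon'/2$ they are bounded on $|y|\le3\varepsilon/4$ by their maxima on
$$\{|x|\le\varepsilon'/2,\ |y|=3\varepsilon/4\}.$$
This compact set misses $\Delta$. We conclude that $\|v\|,\|\rho^\circ\|\le C_0$ near $0$, with $C_0$ independent of $x_0$. By continuity the bound also holds for $x_0=0$.

Part (a) now follows from Lemma 2, because $|z|\le C|\pi|$ gives $\omega\le C|b|^{m\kappa}$.

For (b), a critical $k$ is not divisible by $p$. By Lemma 2 and (4), for $b$ close to $b_0$,
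$$p\,|v^{(k)}(s)\,\rho^{(-k)}(s)|=|\langle v^{(k)},\rho^\circ\rangle|\le C\,C_0^2,$$
where $C$ depends only on $m$ and $\kappa$. Among the positive integers congruent to $k$ mod $p$, those below $k$ are low and those above $k$ are high. So the left side tends to $p\,|v_k\rho_{-k}|$ as $s\to0$. Thus $v_k\rho_{-k}$ is bounded on $D_j\setminus0$. ∎

## 4. Proof of the rank bound for surfaces

**Proposition 4.** *Let $0<\kappa<1/m$. If $R_\kappa$ contains a germ with nonzero differential at $0$, then so does $R_\kappa^+$.*

*Proof.* On each branch, (2) gives two rules.

* **(C1)** If $k,l\ge1$ are not low, then $k+l$ is high. Indeed, $k+l>\max(k,l)\ge\kappa M_{k+l}$.
* **(C2)** If $k$ is not high, $l$ is not low and $1\le l<k$, then $k-l$ is low. Indeed, $M_l<M_k$, so $M_k\le M_{k-l}$, and hence $k-l<\kappa M_{k-l}$.

Call $D_j$ *active* if it has a critical exponent. We may assume that some branch is active. Taking sums over the pairs $(j,k)$ with $k$ critical on $D_j$, put
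$$V=\bigoplus K_j,\qquad \mathcal O_V=\bigoplus\mathcal O_j,\qquad \delta:R_\kappa\to V,\quad v\mapsto(v_k).$$
Multiplication in $V$ is componentwise. The map $\delta$ is $\mathbb C\{x\}$-linear, and its kernel is $R^+_\kappa$.

**Step 1: a second expansion.** Choose $u\in R_\kappa\cap\mathfrak m$ with $du(0)\ne0$, whose order on each $D_j$ is minimal among elements of $R_\kappa\cap\mathfrak m$. This requires avoiding only finitely many proper linear subspaces. The orders are finite because $x\in R_\kappa$. Write $\partial=d/du_0$ on $K_j$. Minimality gives
$$\partial v_0\in\mathcal O_j\qquad\text{for all }v\in R_\kappa.\tag{6}$$

Near $D\setminus0$ the pair $(u,s)$ is also a coordinate system. So there is a second expansion $v=\sum\hat v_ks^k$, whose coefficients are locally functions of $u$. Put $e=\sum_{l\ge1}u_ls^l$. By Taylor's formula, the first expansion is obtained from the second as
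$$v=\sum_k\sum_{i\ge0}\frac{\partial^i\hat v_k}{i!}\,e^is^k .\tag{7}$$
This relation is triangular, so $\hat v_k\in K_j$. The series $e$ has no low exponents. By (C1), $e^i$ has only high exponents for $i\ge2$. We deduce two facts.

(i) *A germ $v\in\mathcal O$ lies in $R_\kappa$ if and only if $\hat v_k=0$ for all low $k$. In that case $v_k=\hat v_k+(\partial v_0)u_k$ for critical $k$.*

To see this, suppose $k$ is the smallest low exponent with $\hat v_k\ne0$. By (C1), the earlier terms of (7) contribute nothing to $s^k$, so $v_k\ne0$. If there is no such $k$, then the terms with $i\ge2$, and those with $i,k\ge1$, contribute only high exponents.

(ii) *If $\rho\in\mathcal O[1/h]$ has $\hat\rho_{-k}=0$ for all high $k$, then $\rho\in L_\kappa$, and $\rho_{-k}=\hat\rho_{-k}$ for critical $k$.*

Indeed, by (C2) the terms of (7) with $i\ge1$ contribute only poles of low order.

Put $A=\mathbb C\{u\}$. By (i), $R_\kappa$ is an $A$-module. The map $c:R_\kappa\to V$, $v\mapsto(\hat v_k)$, is $A$-linear, and
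$$\delta(v)=c(v)+(\partial v_0)\,\delta(u).\tag{8}$$
Let $\operatorname{Tr}$ denote the trace to the fraction field of $A$. Put
$$Q=c(R_\kappa),\qquad Q^\vee=\{a\in V:\operatorname{Tr}(aQ)\subset A\}.$$

**Step 2: duality.** We claim that $Q$ is an $A$-lattice of full rank in $V$, and that
$$Q^\vee\cdot\delta(R_\kappa)\subset\mathcal O_V.\tag{9}$$

Complete $u$ to coordinates $(u,w)$ at $0$. Since $u$ is nonconstant on each $D_j$, the germ $h$ is a unit times a Weierstrass polynomial $H\in A[w]$. Let $W=\bigoplus K_j\supset V$, where the sum is now over all $(j,k)$ with $k$ low or critical. Define
$$\hat c:\mathcal O\to W,\qquad v\mapsto(\hat v_k).$$

For large $N$ this map kills $H^N\mathcal O$, so $\Lambda=\hat c(\mathcal O)$ is finitely generated over $A$. The images of the germs $g\,h_j^k\prod_{i\ne j}h_i^N$, with $g\in\mathcal O$, span $W$ by triangularity. Thus $\Lambda$ is a lattice of full rank in $W$. By (i), $Q=\Lambda\cap V$. Hence $Q$ is a lattice of full rank in $V$, and a direct summand of $\Lambda$.

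Let $a\in Q^\vee$. The functional $\operatorname{Tr}(a\,\cdot)$ on $Q$ extends to an $A$-linear map $\Lambda\to A$. This extension has the form $\operatorname{Tr}(\tilde a\,\cdot)$, where $\tilde a=(\tilde a_{j,k})\in W$ has $V$-component $a$.

For each small $u\ne0$, let $\rho(u,\cdot)$ be the rational function of $w$ that vanishes at infinity, has poles only on $D$, and has the same principal part as
$$\sum_k\frac{\tilde a_{j,k}}k\,s^{-k}$$
at each point of $D_j$. The trace is the sum over these points. So for $v\in\mathcal O$,
$$\sum\operatorname{Res}\,(\rho\,dv)=\operatorname{Tr}\bigl(\tilde a\,\hat c(v)\bigr)\in A,$$
where the residues are taken on the line $u=\text{const}$.

Write $\rho=\sum_{i\ge1}r_i(u)w^{-i}$ at infinity. Taking $v=w^i$ gives $i\,r_i\in A$. The polynomial $H^N\rho$ therefore has coefficients in $A$, and so $\rho\in\mathcal O[1/h]$. By (ii), $\rho\in L_\kappa$ and $\rho_{-k}=a_{j,k}/k$ for critical $k$. Proposition 3(b) now gives (9).

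**Step 3: the shape of $Q$.** By (6), (8) and (9), both $Q^\vee Q$ and $Q^\vee\delta(u)$ lie in $\mathcal O_V$. Since $\operatorname{Tr}\mathcal O_V\subset A$ and $Q^{\vee\vee}=Q$, we obtain
$$\mathcal O_VQ=Q,\qquad \delta(u)\in Q,\qquad \delta(R_\kappa)\subset Q .$$

So $Q$ is generated over $\mathcal O_V$ by an invertible element of $V$. Hence the trace dual of $\mathcal O_V$ equals $Q^\vee Q$, and is contained in $\mathcal O_V$. If $u=t^n$ with $n\ge2$ on the normalization of an active branch, then $t^{-1}$ would lie in this trace dual. Therefore *$u$ has order one on every active branch*.

**Step 4: a decomposition of $R_\kappa$.** Let $R'\subset R_\kappa$ consist of the germs of order at least two on every active branch. We claim that
$$R_\kappa=\mathbb C+\mathbb Cu+R'.\tag{10}$$
This is clear if there is only one active branch. It is also clear if the differentials at $0$ of all elements of $R_\kappa$ are multiples of $du(0)$.

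If the latter condition fails, we can take $w\in R_\kappa$. Then $1$ is not low on any branch, since $u_1$ and $w_1$ cannot both vanish. By (2), every $k\ge2$ is high. So $R_\kappa=\mathcal O$, and $c(v)$ is the restriction of $(\partial v/\partial w)/(\partial h/\partial w)$ to the active branches.

Thus $(\partial h/\partial w)\,Q$ is the image of the ring homomorphism $\mathcal O\to\mathcal O_V$. This image is an $\mathcal O_V$-module containing $1$, so it is all of $\mathcal O_V$. Hence $\mathcal O_V$ is local, and there is only one active branch. This proves (10).

**Step 5: correcting $u$.** Since $c(1)=c(u)=0$, (10) gives $c(R')=Q$. For $v\in R'$ and $i\ge0$, we have $u^iv\in R'$, and (8) gives
$$\delta(u^iv)=u^ic(v)+\partial(u_0^iv_0)\,\delta(u)\equiv u^ic(v)\pmod{u^{i+1}Q}.$$
Hence $Q=\delta(R')+u^NQ$ for every $N$.

Now $Q$ is a finite $\mathbb C\{x\}$-module, $\delta(R')$ is a submodule, and $u^NQ\subset xQ$ for large $N$. By Nakayama's lemma, $\delta(R')=Q$.

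Choose $v\in R'$ with $\delta(v)=\delta(u)$. Then $u-v\in R_\kappa^+$. It has order one on an active branch, so its differential at $0$ is nonzero. ∎

**Conclusion for $d=2$.** For small $\kappa$ we have $R_\kappa=\mathcal O$. As $\kappa$ increases in $(0,1/m)$, the space $R_\kappa$ changes only at the finitely many values $k/M_k$ in that interval. Just after such a value $\kappa_0$ it equals $R^+_{\kappa_0}$. By Proposition 4, every $R_\kappa$ with $\kappa<1/m$ contains a germ $u$ with $du(0)\ne0$.

Take $\kappa=2/(3m)$, and let $\bar u$ be the mean of $u$ over the fibres of $\pi$. It is holomorphic on $B$. Since $d\pi_0=0$, Proposition 3(a) gives
$$|u(P)-\bar u(\pi(P))|\le C|\pi(P)|^{2/3}=O(|P|^{4/3}).$$
But $u-\bar u\circ\pi$ has differential $du(0)\ne0$ at the origin. This contradiction proves that $d\psi_0\ne0$. ∎

## 5. Proof of Theorem A

Write $S$ for the source and $X$ for the image of $\psi$. Since $\psi$ is a homeomorphism onto $X$, we regard $\mathcal O_X$ as a subsheaf of $\mathcal O_S$.

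The corank-one case is classical. It rests on two facts.

* **Non-splitting** [Ga, La, Le]. In a small deformation of an isolated hypersurface singularity with Milnor number $\mu>0$, a fibre whose Milnor numbers add up to $\mu$ has exactly one singular point.
* **Equisingularity** [LR]. A $\mu$-constant family of plane branches has constant embedded topological type. Hence its Puiseux characteristic, multiplicity and semigroup are constant.

**Lemma 5.** *An injective germ of corank one has the normal form of Theorem A. Let $\Gamma$ be the semigroup of its branches, and let $h$ be any reduced equation of $\{s=0\}$. Then:*

*(a) $\mathcal O_S/\mathcal O_X$ is free over $\mathbb C\{t\}$, with basis $h^k$ for $k\in\mathbb N\setminus\Gamma$;*

*(b) the order along $\{s=0\}$ of a nonzero element of $\mathcal O_X$ belongs to $\Gamma$.*

*Proof.* Write $\psi=(t,y(t,s),z(t,s))$ with $p=\operatorname{ord}y(0,s)<\operatorname{ord}z(0,s)$. Let $C_t$ be the image of the slice over $t$.

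Both $\mathcal O_X$ and $\mathcal O_S$ are free of rank $p$ over $\mathbb C\{t,y\}$. The inclusion remains injective on each slice, because $z$ separates the points of the fibres of $y$. So the quotient is finite and flat over $\mathbb C\{t\}$, and the total $\delta$-invariant of $C_t$ is constant.

All singularities of $C_t$ are unibranch, so $\mu=2\delta$ at each of them. By the two facts above, $C_t$ has a single singular point, with the same Puiseux characteristic as $C_0$. Let $s(t)$ be its parameter.

The multiplicity there is $p$, so all $p-1$ zeros of $\partial y/\partial s$ on the slice lie at $s(t)$. Hence $s(t)$ is holomorphic. Translating and extracting a $p$-th root gives the normal form. Part (a) follows from Nakayama's lemma, and (b) by restriction to a general slice. ∎

It remains to prove the rank bound. It is trivial for $d=1$ and was proved above for $d=2$. Let $d\ge3$, and assume it in dimension $d-1$.

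At a point where $d\psi\ne0$, the germ is an unfolding of an injective germ in dimension $d-1$ with the same corank. So its corank is at most one. The analytic set $\{d\psi=0\}$ is discrete, since $\psi$ is injective and is locally constant on it. Suppose that $d\psi_0=0$. Then at every other nearby point, $\psi$ is an embedding or is described by Lemma 5.

It suffices to find a germ $u$ with $du(0)\ne0$ that belongs to $\mathcal O_X$ away from $0$. Indeed, $X$ is a hypersurface and so has depth $d\ge2$. Therefore $u$ belongs to $\mathcal O_X$ at $0$ as well. Then $u=U\circ\psi$ for a holomorphic $U$, contradicting $d\psi_0=0$.

Let $D$ be the locus where $\psi$ is not an immersion. If $D=\{0\}$, any coordinate function will do. Otherwise $D=\{h=0\}$ is a reduced hypersurface, smooth away from $0$. Since $\dim D\ge2$, it is normal.

Along $D\setminus0$, the kernel of $d\psi$ is a line transverse to $D$. It has a unique holomorphic generator $\xi$ with $dh(\xi)=1$. By normality, $\xi$ extends to $D$. Hence $dh(0)\ne0$, and $D$ is smooth. In particular $D\setminus0$ is connected, so the semigroup $\Gamma$ is constant along it.

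Start with a function $u$ such that $u|_D$ has nonzero differential at $0$. Near each point of $D\setminus0$, Lemma 5(a) gives
$$u\equiv\sum_{k\notin\Gamma}g_k(t)\,h^k\pmod{\mathcal O_X}.$$
Suppose the sum is nonzero, and let $k$ be its lowest index. Two such sums, formed in different local coordinates, differ by an element of $\mathcal O_X$. By Lemma 5(b), they have the same lowest index and the same leading coefficient on $D$.

So $k$ is constant along $D\setminus0$, and the coefficients $g_k$ glue to a holomorphic function there. By Hartogs' theorem this function extends to $D$, and then to a function $G$ on $S$.

Replace $u$ by $u-Gh^k$. This does not change $u|_D$, because $k\ge1$. The new function lies locally in $\mathcal O_X+h^{k+1}\mathcal O_S$. By Lemma 5(b), its sum involves only indices greater than $k$.

Since $\Gamma$ has finitely many gaps, after finitely many steps $u$ belongs to $\mathcal O_X$ away from $0$. Its differential at $0$ is still nonzero. This contradiction, together with Lemma 5, proves Theorem A. ∎

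## 6. Proof of Theorem B

Let $P=\varphi_f\mathbb Q[n]$ be the perverse sheaf of vanishing cycles on a small ball, and let $\mathcal O$ now denote the structure sheaf of that ball. We use the following results of Saito.

**(H1)** [S1, S2] The sheaf $P$ underlies a mixed Hodge module whose weight-graded pieces are polarizable pure Hodge modules. Its filtered $\mathcal D$-module is a sum of monodromy eigenmodules $(\mathcal M_\lambda,F)$, compatibly with the weight filtration $W$.

**(H2)** [S3, formula (5) and §1.3] There is a decreasing filtration of $\mathcal O$ by ideals $\tilde V^\alpha$, the microlocal $V$-filtration, such that
$$\operatorname{Gr}_{\tilde V}^{\alpha+p}\mathcal O\cong\operatorname{Gr}^F_p\mathcal M_\lambda\qquad\bigl(0<\alpha\le1,\ p\in\mathbb Z,\ \lambda=e^{-2\pi\sqrt{-1}\alpha}\bigr).$$
At a critical point there is a smallest index with nonzero graded piece, the minimal exponent. At that index the filtration equals $\mathcal O$.

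**(H3)** [S1, S2] A polarizable pure Hodge module is a direct sum of modules with strict support. A module with strict support is the unique, functorial extension of its generic variation of Hodge structure. Filtered direct images under projective morphisms, in particular finite ones, are strict.

Assume $\beta_f=0$. By [Ma], $\Sigma$ is irreducible. Let $\mu$ be the transversal Milnor number, let $\nu:\tilde\Sigma\to\Sigma$ be the normalization, and let $j:\Sigma\setminus0\to\Sigma$ be the inclusion.

**Step 1: $P$ has no composition factor supported at $0$.** On $\Sigma\setminus0$ we have $P=L[1]$, for a local system $L$ of rank $\mu$. The stalks at the origin are
$$\mathcal H^{-1}(P)_0=\tilde H^{n-1}(F_f;\mathbb Q),\qquad\mathcal H^0(P)_0=\tilde H^n(F_f;\mathbb Q).$$
By perversity, $\mathcal H^{-1}(P)\to j_*L$ is injective. So $\tilde b_{n-1}\le\dim(j_*L)_0\le\mu$.

The equality $\beta_f=0$ now forces $\tilde b_n=0$ and $\mathcal H^{-1}(P)=j_*L$, with $L$ constant. Thus $P$ is a sum of $\mu$ copies of the simple perverse sheaf $\nu_*\mathbb Q[1]$.

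**Step 2: a cyclic Hodge piece.** Apply (H2) at the minimal exponent. We obtain $\lambda$ and $p$ such that, at the origin, $F_{p-1}\mathcal M_\lambda=0$ and $F_p\mathcal M_\lambda$ is a nonzero quotient of $\mathcal O_0$. Let $\ell$ be the largest integer for which
$$G=(F_p\operatorname{Gr}^W_\ell\mathcal M_\lambda)_0\ne0 .$$
Then $G$ is a quotient of $(F_p\mathcal M_\lambda)_0$. It is therefore generated by one element over $\mathcal O_0$.

**Step 3: $G$ is a module over the normalization.** By Step 1, the weight-$\ell$ piece of the vanishing-cycle Hodge module has strict support $\Sigma$. By (H3), it is the direct image of a pure Hodge module with strict support on the disc $\tilde\Sigma$. This identification respects the eigenspace decomposition.

Let $\mathcal N_\lambda$ be the corresponding filtered eigenmodule on the disc. It has no sections supported at the origin. So its lowest nonzero Hodge piece is a torsion-free coherent sheaf, hence free of some rank $r\ge1$.

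Use right $\mathcal D$-modules, which only shifts the indices and tensors with a trivial line bundle. The lowest filtered piece of the complex computing $\nu_+\mathcal N_\lambda$ has just one term, namely $\nu_*$ of the lowest Hodge piece of $\mathcal N_\lambda$. By strictness, this term is the lowest Hodge piece of the direct image. Therefore
$$G\cong\mathbb C\{t\}^{\,r},$$
where $t$ is a coordinate on $\tilde\Sigma$ and $\mathcal O_0$ acts through $\nu$.

The minimal number of generators of this $\mathcal O_0$-module is
$$r\cdot\dim_{\mathbb C}\bigl(\mathbb C\{t\}/\mathfrak m_0\mathbb C\{t\}\bigr)=r\cdot\operatorname{mult}_0\Sigma .$$
By Step 2 this number is $1$. Hence $\Sigma$ is smooth.

Finally, when $\Sigma$ is smooth, $\beta_f$ equals the zeroth Lê number for a general linear form. Its vanishing means that the relative polar curve is empty. The parallel hyperplane sections then all have Milnor number $\mu$ along $\Sigma$ [HM, §2]. ∎
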